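\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbf C}\newcommand{\bP}{\mathbf P}\newcommand{\bQ}{\mathbf Q}
\newcommand{\bR}{\mathbf R}\newcommand{\bZ}{\mathbf Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}\newcommand{\fg}{\mathfrak g}
\newcommand{\db}{\bar\partial}
\newcommand{\ctr}{\mathbin{\lrcorner}}
\DeclareMathOperator{\Alb}{Alb}\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Sing}{Sing}
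\DeclareMathOperator{\ad}{ad}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\title[Algebraic approximation of threefolds]
{Algebraic approximation of threefolds by compactly supported deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of Lin's theorem that threefolds in the Fujiki class $\cC$
with rational singularities have algebraic approximations. The proof needs only
normality, and the approximation can be taken constant near any given Moishezon
subvariety. In this form the statement is bimeromorphically invariant. We check
it on Fujiki's models by changing the complex structure on a compact set
disjoint from the subvariety.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Kodaira problem for threefolds}

An \emph{algebraic approximation} of a compact complex variety is a proper flat
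deformation of it whose fibers are Moishezon over a dense subset of the base.
Compact K\"ahler surfaces have such deformations by Kodaira~\cite{Kod}, while
Voisin~\cite{Voi04} found K\"ahler manifolds with none in each dimension at least
$4$. The remaining dimension was settled by Lin, who worked in the Fujiki class
$\cC$ of varieties bimeromorphic to compact K\"ahler manifolds.

\begin{thm}[{Lin~\cite[Theorem 1.3]{Lin1}}]\label{thm-Lin}
If a compact complex threefold lies in the class $\cC$ and has rational
singularities, then it admits an algebraic approximation.
\end{thm}

For a K\"ahler manifold the nearby Moishezon fibers are K\"ahler, hence
projective, so this answers Kodaira's problem in dimension $3$.

Lin's proof occupies~\cite{Lin1} and two companion papers~\cite{Lin2,Lin3}, and
we know of no other. Our purpose is to give a much shorter one. The saving comes
from proving a stronger statement.

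\begin{Def}\label{def-const}
All our deformations of $X$ are complex space structures on the topological space
$X\times\Delta$, with $\Delta$ a polydisc, such that the projection to $\Delta$ is
holomorphic and flat and the fiber $X_0$ is $X$. Such a deformation is
\emph{constant near} a closed set $Z\subset X$ if it is the product structure on
$N\times\Delta$ for some neighborhood $N$ of $Z$. A \emph{Moishezon subset} of $X$
is a closed analytic subset whose irreducible components are Moishezon.
\end{Def}

\begin{thm}\label{thm-main}
Every normal compact threefold $X$ in the class $\cC$ has the following property.
\begin{itemize}
\item[$(\star)$] For each Moishezon subset $Z\subset X$, there is an algebraic
approximation of $X$ which is constant near $Z$.
\end{itemize}
In particular, $X$ has a locally trivial algebraic approximation over a polydisc.
\end{thm}

Rational singularities are normal, so this contains Theorem~\ref{thm-Lin}. The
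condition on $Z$ is necessary, since $Z$ embeds in every fiber. Normality cannot
be dropped: Jiang~\cite{Jia} has found a threefold in $\cC$ with normal crossings
and no algebraic approximation.

\subsection{The general approach}

It is Lin's idea to pass between bimeromorphic models by means of deformations
which are trivial near a subvariety~\cite[Proposition 1.7]{Lin1}. He uses curves
and points. This lets him go up to a resolution, and rational singularities are
then needed to come down. The exceptional locus of a modification of a normal
threefold is Moishezon, so with all Moishezon subsets allowed one can move in both
directions.

\begin{pro}\label{pro-bim}
Property $(\star)$ is a bimeromorphic invariant of normal compact threefolds.
\end{pro}

\subsection{Bimeromorphic models}

We may therefore work on any convenient model. Fujiki's classification yields
three types.

\begin{pro}\label{pro-models}
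A threefold in $\cC$ which is not Moishezon is bimeromorphic to a normal threefold
of one of the following types.
\begin{enumerate}[label=\textup{\Roman*.}]
\item A compact K\"ahler manifold $X$ with a fibration $f:X\to B$ onto a
projective manifold, such that no Moishezon subset of $X$ dominates $B$, and
either
\begin{itemize}
\item $\dim B=2$, the general fiber is elliptic and all fibers are Moishezon; or
\item $\dim B=1$, and the general fiber is an abelian surface or a flat
$\bP^1$-bundle over an elliptic curve.
\end{itemize}
\item A quotient $P/G$. Here $P$ is a compact K\"ahler manifold with a free
holomorphic action of a complex torus $A$, the group $G$ is a finite group of
automorphisms of $P$ normalizing $A$, and either
\begin{itemize}
\item $P=A$ and the algebraic dimension $a(A)$ is $0$; or
\item $A$ is a non-projective $2$-torus and no curve of $P$ dominates $P/A$.
\end{itemize}
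\item A $\bP^1$-fibration over a surface of algebraic dimension $0$ in $\cC$; or
the quotient $(S'\times C)/G$ by a finite diagonal action, where $C$ is a smooth
projective curve and $S'$ is a smooth compact K\"ahler surface with $a(S')=0$.
\end{enumerate}
\end{pro}

\subsection{Algebraic approximations of the models of types I and II}

\begin{pro}\label{pro-I}
Threefolds of type \textup{I} satisfy $(\star)$.
\end{pro}

\begin{pro}\label{pro-II}
Threefolds of type \textup{II} satisfy $(\star)$.
\end{pro}

In both cases we reglue the manifold by flows of commuting vector fields and apply
Green's density criterion. Regluing by translations goes back to
Kodaira~\cite{Kod} and underlies the tautological families
of~\cite{Cla,CHL,Lin2,Lin3}. Buchdahl~\cite{Buc} and Graf~\cite{Gra} applied
Green's criterion to the Kodaira problem. The argument closest to our proof of
Proposition~\ref{pro-I} is that of Hacon and Wang~\cite{HW} for minimal K\"ahler
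varieties. They contract vertical vector fields with a K\"ahler class, use the
Leray spectral sequence, work modulo the cohomology of the base, and correct the
resulting class by fiber integration. These steps all appear below.

What we add is that the regluing cocycles may be taken with \emph{compact support}
in a Zariski open subset of the base. The relevant classes of $H^2(X,\cO_X)$ have
compact support for a topological reason, familiar from the proofs of injectivity
theorems~\cite{EV}. As a result, the only degenerate fibers we have to examine are
multiples of smooth elliptic curves. One argument then replaces the use
of~\cite{Lin2}, of~\cite{Lin3} and of~\cite[\S6]{Lin1}. The Hodge structure it
uses is a variant of one in~\cite{Lin2}, where formal neighborhoods are preserved
rather than actual ones.

\subsection{Algebraic approximations of the models of type III}

\begin{pro}\label{pro-III}
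Threefolds of type \textup{III} satisfy $(\star)$.
\end{pro}

Here we contract all the curves of the base surface. Over the resulting orbifold,
a $\bP^1$-fibration is encoded by a bundle of Lie algebras $\mathfrak{sl}_2$. We
deform the surface and the bundle by the implicit function theorem, in the manner
of~\cite{KNS}. Standard conic bundles and twisted sheaves are not needed. The
distinction between bundles with and without infinitesimal automorphisms is
modeled on the case distinctions of Schrack~\cite{Sch} and Lin~\cite[\S5]{Lin1}.
The description of a symplectic surface by a closed complex $2$-form is classical;
see~\cite{SV} for its use together with Moser's method.

\subsection{Organization and dependence on earlier work}

Section~\ref{sec-prelim} contains the general lemmas and
Proposition~\ref{pro-bim}. The models are constructed in \S\ref{sec-models} and
treated in \S\S\ref{sec-I}--\ref{sec-III}. Besides standard Hodge theory, surface
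theory, elliptic theory and Hironaka's theorems, we rely on the classification
stated as Theorem~\ref{thm-Fujiki}. It says nothing about deformations, and it is
equally an input to~\cite{Lin1}. We use no result of~\cite{Lin1,Lin2,Lin3}, and no
earlier existence theorem for algebraic approximations.

\section{Preliminaries and general results}\label{sec-prelim}

\subsection{Conventions and Moishezon subsets}\label{ssec-conv}

Varieties are compact, reduced and irreducible. A \emph{fibration} is a surjective
holomorphic map with connected fibers, and a $\bP^1$-fibration is one with general
fiber $\bP^1$. The polydisc $\Delta$ is shrunk around $0$ without notice, and we
identify $H^2(X_t,\bQ)$ with $H^2(X,\bQ)$. We write $T_{X/B}$ for the sheaf of
vertical vector fields. The contraction of $\xi\in H^q(X,T_X)$ with a $(1,1)$-class
$\alpha$ is $\xi\ctr\alpha\in H^{q+1}(X,\cO_X)$.

We use the following standard facts~\cite{Uen,Hir}. Analytic sets of dimension at
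most $1$ are Moishezon. Subvarieties, images and generically finite covers of
Moishezon varieties are Moishezon, and so are spaces projective over them. A
Moishezon variety has a projective resolution; hence if it dominates a curve, then
some curve in it does. Finally, every modification is dominated by a projective
one, so the preimage of a Moishezon subset under a modification is Moishezon.

\begin{lem}\label{lem-Moi}
Let $f:X\to B$ be a surjective map of varieties, with $B$ Moishezon and general
fiber $F$ of dimension $d\in\{1,2\}$. Then $X$ is Moishezon in each of these cases:
\begin{enumerate}[label=\textup{\roman*)}]
\item $X$ is smooth, $f$ is a fibration, and $\cL^d\cdot F>0$ for some line bundle
$\cL$;
\item $d=1$ and some proper analytic subset of $X$ dominates $B$.
\end{enumerate}
\end{lem}

\begin{proof}
i) Choose a smooth fiber at which all the sheaves $f_*\cL^m$, $m\in\bZ$, commute
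with base change. By Riemann--Roch, $\cL$ or its dual is big on this fiber. So for
some $m$ the map $X\dashrightarrow\bP(f_*\cL^m)$ is generically finite onto its
image, which is projective over $B$.

ii) Resolve $X$, take the Stein factorization, and apply i) to a divisor which
dominates the base.
\end{proof}

\subsection{Bimeromorphic invariance}

\begin{proof}[Proof of Proposition~\ref{pro-bim}]
It suffices to treat a modification $\mu:X'\to X$ of normal threefolds. It is an
isomorphism over the complement of an analytic set $Z_0\supset\Sing X$ of dimension
at most $1$. Images and preimages under $\mu$ of Moishezon subsets are Moishezon.
So in testing $(\star)$ we need only consider Moishezon subsets $Z\supset Z_0$ of
$X$, and their preimages $Z'$ in $X'$.

A deformation of $X$ constant near $Z$ is the same as a deformation of
$X\setminus Z$ which is the product structure outside $K\times\Delta$ for some
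compact $K\subset X\setminus Z$. Since $X\setminus Z\simeq X'\setminus Z'$, this is
also the same as a deformation of $X'$ constant near $Z'$. Under this
correspondence $\mu:X'_t\to X_t$ remains a modification, so $X_t$ is Moishezon if
and only if $X'_t$ is.
\end{proof}

\subsection{Green's density criterion}

We need~\cite[Proposition 5.20]{VoiII} for a subquotient of $H^2$, and recall its
proof.

\begin{lem}\label{lem-Green}
Let $(X_t)$ be a deformation of a compact K\"ahler manifold $X$, with
Kodaira--Spencer map $\kappa$. Let $K\subset L\subset H^2(X,\bQ)$ be subspaces
which are Hodge substructures for every $t$. Let $\alpha\in L_\bR$ be of type
$(1,1)$ on $X$, and assume that on $X$
\[
L^{0,2}\subset K^{0,2}+\kappa(T_0\Delta)\ctr\alpha .
\]
Fix a neighborhood of $\alpha$ in $L_\bR$. Then for a dense set of $t$ near $0$,
this neighborhood contains a rational class whose image in $L/K$ has type $(1,1)$
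on $X_t$. If $K=0$ and $\alpha$ is K\"ahler, then $(X_t)$ is an algebraic
approximation.
\end{lem}

\begin{proof}
Put $W=L/K$. The equation $x^{0,2}_t=0$ defines a real vector subbundle
$\mathcal N$ of $\Delta\times W_\bR$. By Griffiths' formula, the derivative of
$x_t^{0,2}$ in $t$ at $(0,\alpha)$ is
$\pm\kappa(\cdot)\ctr\alpha:T_0\Delta\to W^{0,2}$, which is onto. So
$\mathcal N\to W_\bR$ is a submersion at $(0,\alpha)$, and the points $(t,x)$ with
$x$ rational are dense in $\mathcal N$ near $(0,\alpha)$. As
$\mathcal N\to\Delta$ is open, the first claim follows. For the second, a real
$(1,1)$-class on $X_t$ close to a K\"ahler class of $X$ is K\"ahler when $t$ is
small, and Kodaira's embedding theorem applies.
\end{proof}

\subsection{Regluing by commuting vector fields}

\begin{lem}\label{lem-twist}
Let $X$ be a compact complex manifold and $Z\subset X$ a closed set. Let $\cA$ be a
sheaf of $\bC$-vector spaces of pairwise commuting holomorphic vector fields on
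$X\setminus Z$, and let $V\subset H^1_c(X\setminus Z,\cA)$ be a finite-dimensional
subspace. Then $X$ has a deformation over a polydisc in $V$, constant near $Z$,
whose Kodaira--Spencer map is, up to sign, the natural map $V\to H^1(X,T_X)$.
Moreover:
\begin{enumerate}[label=\textup{\roman*)}]
\item a holomorphic map $f:X\to B$ for which $\cA$ is vertical stays holomorphic;
\item if a finite group $G$ acts on $(X,Z,\cA)$ and fixes $V$ pointwise, then the
deformation can be chosen so that the action stays holomorphic.
\end{enumerate}
\end{lem}

\begin{proof}
Extend $\cA$ by zero to a subsheaf of $T_X$, so that $V\subset H^1(X,\cA)$.
Represent $t\in V$ by a \v Cech cocycle $\xi_{ij}(t)$, linear in $t$, on a finite
open cover $\{U_i\}$. After shrinking the cover, the $\xi_{ij}(t)$ are defined near
$\overline U_i\cap\overline U_j$ and vanish on a fixed neighborhood of $Z$. Take a
partition of unity $\{\rho_j\}$ subordinate to the cover, and define
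\[
\Phi_i:U_i\times\Delta\to X\times\Delta,\qquad
\Phi_i(x,t)=\Bigl(\exp\Bigl(\sum_j\rho_j(x)\,\xi_{ij}(t)\Bigr)(x),\ t\Bigr).
\]
Here the numbers $\rho_j(x)$ are frozen, and $\exp$ is the time-one flow of the
resulting holomorphic vector field near $x$. For small $\Delta$, the $\Phi_i$ are
local diffeomorphisms, and they are the identity for $x$ near $Z$. Since
$\xi_{ij}=\xi_{ik}+\xi_{kj}$ and the fields commute, $\Phi_i$ is the composite of
$\Phi_k$ with the holomorphic map $(y,t)\mapsto(\exp(\xi_{ik}(t))(y),t)$. So the
complex structures pulled back by the $\Phi_i$ agree on overlaps. The
Kodaira--Spencer map is read off from these transition maps.

In i), the $\Phi_i$ preserve $f$. In ii), take the cover and the partition of unity
to be permuted by $G$, and average the cocycles. Then $G$ permutes the $\Phi_i$ by
conjugation.
\end{proof}

\subsection{Two lemmas on holomorphic forms}

\begin{lem}\label{lem-contr}
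Let $F$ be a compact K\"ahler manifold of dimension $d$, and let
$\fa\subset H^0(F,T_F)$ be a subspace whose evaluation pairing with
$H^0(F,\Omega^1_F)$ is perfect. If $\alpha$ is a $(1,1)$-class with
$\alpha^d\neq0$, then $v\mapsto v\ctr\alpha$ is an isomorphism
$\fa\to H^1(F,\cO_F)$.
\end{lem}

\begin{proof}
The dimensions agree. Given $0\ne v\in\fa$, choose a holomorphic $1$-form $\eta$
with $\eta(v)=1$. Represent $\alpha$ by a closed $(1,1)$-form. Contracting the
identity $\eta\wedge\alpha^d=0$ with $v$ gives
$\alpha^d=d\cdot\eta\wedge(v\ctr\alpha)\wedge\alpha^{d-1}$. Integrating, we see
that $v\ctr\alpha$ is not $\db$-exact.
\end{proof}

\begin{lem}\label{lem-supp}
Let $X$ be a smooth compact K\"ahler threefold and $Y\subsetneq X$ an analytic
subset. Let $\sigma$ be a holomorphic $2$-form on $X$ whose pullback to the smooth
locus of $Y$ is zero. Then $[\bar\sigma]\in H^2(X,\cO_X)$ comes from
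$H^2_c(X\setminus Y,\cO)$.
\end{lem}

\begin{proof}
Let $\mu:X'\to X$ be a modification, isomorphic over $X\setminus Y$, with $X'$
smooth and $Y'=\mu^{-1}(Y)$ a simple normal crossing divisor. Consider the complex
of holomorphic forms on $X'$ whose pullback to each component of $Y'$ is zero. It
resolves the extension by zero of $\bC_{X\setminus Y}$, because the radial homotopy
in the Poincar\'e lemma preserves coordinate hyperplanes. The form $\mu^*\sigma$ is
a closed section of this complex. As $\mu^*$ is injective on cohomology,
$[\sigma]\in H^2(X,\bC)$ comes from $H^2_c(X\setminus Y,\bC)$. So does its
conjugate. Now apply the map of sheaves $\bC\to\cO$.
\end{proof}

\section{Bimeromorphic models of non-algebraic threefolds}\label{sec-models}

\subsection{Fujiki's classification}

\begin{thm}\label{thm-Fujiki}
A threefold in $\cC$ of algebraic dimension at most $1$ is bimeromorphic to one of
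the following:
\begin{enumerate}[label=\textup{\alph*)}]
\item a manifold with a fibration onto a smooth projective curve $B$, such that no
curve dominates $B$ and the general fiber is a $2$-torus or a $\bP^1$-bundle of
invariant $e=0$ over an elliptic curve;
\item the quotient of a $3$-torus of algebraic dimension $0$ by a finite group;
\item a threefold of type \textup{III}.
\end{enumerate}
\end{thm}

This is~\cite[Theorem on p.~236, Theorem 3, Proposition 14.1]{Fuj}; see
also~\cite[\S7]{CP}. Fujiki's list has one more entry, the simple threefolds. These
fall under b) as a consequence of abundance, by~\cite[Theorem 1.2]{CHP}
and~\cite[Corollary 1.4]{DO}. The absence of dominating curves in a)
is~\cite[Lemma 11.1]{Fuj} for tori. For ruled fibers it follows from Campana's
theorem~\cite{Cam} that a variety in $\cC$ is Moishezon if two general points are
joined by a chain of curves.

The next lemma is a form of~\cite[Remark 13.1]{Fuj}.

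\begin{lem}\label{lem-princ}
Let $f:X\to B$ be as in \textup{a)}, with $X$ K\"ahler. Suppose that $f$ is a
smooth family of tori over a Zariski open set $B^\circ$, and that some fiber $F$
over $B^\circ$ is not projective. Then $X$ is bimeromorphic to a threefold of type
\textup{II}.
\end{lem}

\begin{proof}
Let $\omega$ be a K\"ahler class. Some holomorphic $2$-form $\sigma$ on $X$ is
nonzero on $F$, since otherwise rational classes near $\omega$ would restrict to
K\"ahler classes of $F$. The monodromy on $H^2(F,\bR)$ preserves a lattice and
fixes $\operatorname{Re}\sigma$, $\operatorname{Im}\sigma$ and $\omega$. The
orthogonal complement of these classes is negative definite, so this monodromy is
finite. Since $H^2(F)=\bigwedge^2H^1(F)$, the monodromy on $H^1(F)$ is finite too.

Choose a finite Galois cover $C\to B$, with group $G$, which kills the monodromy.
We also require that its ramification index over each $b\notin B^\circ$ be
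divisible by the multiplicity of some component of $f^{-1}(b)$. Let $X_1$ be a
K\"ahler resolution of $X\times_BC$ which is an isomorphism over $B^\circ$. Then
$X_1\to C$ has a local section at every point, coming from a disc transverse to
such a component. So small loops around the critical values lift to contractible
loops, and
\[
H_1(F,\bZ)\to H_1(X_1,\bZ)\to H_1(C,\bZ)\to0
\]
is exact. The first map is injective, because monodromy invariant classes of $F$
come from $X_1$. This is the global invariant cycle
theorem~\cite[4.1.1]{Del}, whose proof applies to compact K\"ahler manifolds.

Hence $\Alb X_1\to\Alb C$ is surjective with kernel $A=\Alb F$. The K\"ahler
manifold $P=C\times_{\Alb C}\Alb X_1$ is a principal $A$-bundle over $C$. The map
$X_1\to P$ is an isomorphism on general fibers, so it is bimeromorphic. By
functoriality of the Albanese map, the bimeromorphic action of $G$ on $X_1$ induces
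a holomorphic action on $P$ normalizing $A$, and $X$ is bimeromorphic to $P/G$.
Finally, a curve of $P$ dominating $C$ would have a Moishezon preimage in $X_1$,
and so would give a curve of $X$ dominating $B$.
\end{proof}

\subsection{Proof of Proposition~\ref{pro-models}}

In algebraic dimension $2$, the algebraic reduction is an elliptic
fibration~\cite[Theorem 12.4]{Uen}. By flattening~\cite{Hir}, it has a model
$X_1\to B$ with $X_1$ normal, $B$ smooth and projective, and all fibers of
dimension $1$. Let $X\to X_1$ be a K\"ahler resolution. The fibers of $X\to B$ are
preimages of curves under a modification, so they are Moishezon. No Moishezon
subset dominates $B$, by Lemma~\ref{lem-Moi}.ii). So $X$ is of type I.

In algebraic dimension at most $1$, only case a) of Theorem~\ref{thm-Fujiki} needs
attention. The center of a modification has dimension at most $1$, so it does not
dominate $B$. We may therefore pass to a K\"ahler model without changing the
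general fiber. A $\bP^1$-bundle with $e=0$ over an elliptic curve is the
projectivization of $\cO\oplus\cL$ with $\deg\cL=0$, or of the nonsplit extension
of $\cO$ by $\cO$~\cite[V.2]{Har}. These bundles are flat. So we are in type I,
unless Lemma~\ref{lem-princ} applies and puts us in type II. \qed

\section{Fibrations with projective fibers}\label{sec-I}

Let $f:X\to B$ be of type I and let $Z\subset X$ be a Moishezon subset. Fix a
general fiber $F$ and put $d=\dim F$.

\subsection{Choosing an open subset of the base}

\begin{lem}\label{lem-U}
There are a nonempty Zariski open set $U\subset B$ and a subsheaf
$\fa\subset(f_*T_{X/B})|_U$ of commuting vector fields such that:
\begin{enumerate}[label=\textup{\roman*)}]
\item $Y=X\setminus f^{-1}(U)$ contains $Z\cup F$, and $Y$ is Moishezon if $d=1$;
\item $R^2f_*\cO_X$ is locally free on $U$;
\item for every $(1,1)$-class $\alpha$ on $X$ with $\alpha^d\cdot F\ne0$,
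contraction with $\alpha$ is an isomorphism $\fa\to(R^1f_*\cO_X)|_U$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Sigma\subsetneq B$ be the union of $f(Z\cup F)$ and the critical values of
$f$.

Suppose that $d=2$. On a general fiber, every linear form on $H^0(\Omega^1)$ is
evaluation on a vector field. In the ruled case, such a field is obtained by
lifting a translation field with the flat connection. Choose
$U\subset B\setminus\Sigma$ over which all fibers are of this kind, and over which
$f_*T_{X/B}$, $f_*\Omega^1_{X/B}$ and the $R^if_*\cO_X$ are locally free and
commute with base change. As $U$ is Stein, the surjection
$f_*T_{X/B}\to(f_*\Omega^1_{X/B})^\vee$ has a section over $U$. Let $\fa$ be its
image. Its sections commute, because either the fibers are tori or $\fa$ has rank
$1$. Lemma~\ref{lem-contr} gives iii).

Suppose that $d=1$. We take $\fa=f_*T_{X/B}$, whose sections commute since they do
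so on general fibers. Properties ii) and iii) hold over $B\setminus\Sigma$, with
$R^2f_*\cO_X=0$. However, $f^{-1}(\Sigma)$ may have components $E$ which are not
Moishezon. All fibers being Moishezon, such an $E$ is a surface mapping onto a
curve $D\subset\Sigma$. It suffices to show that for all but finitely many $b\in D$
the fiber $f^{-1}(b)$ misses $Z\cup F$, and ii) and iii) hold near $b$. We then
obtain $U$ by adding to $B\setminus\Sigma$ those of these points which are smooth
on $\Sigma$, for each such $D$.

By Lemma~\ref{lem-Moi}.ii), every proper analytic subset of $E$ has finite image in
$D$. So for general $b\in D$, the curve $E\cap f^{-1}(b)$ misses $Z\cup F$, the
other components of $f^{-1}(D)$, the singular locus of $E$ and the critical locus
of $E\to D$. As $f^{-1}(b)$ is connected, it equals this curve as a set.

Take coordinates $(x,y)$ on a bidisc $V$ around $b$ with $D=\{x=0\}$, and let $m$
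be the multiplicity of $E$ in $f^*D$. Near each point of the fiber, $f$ has the
form $(u,y,w)\mapsto(u^m,y)$. Let $f':X'\to V'$ be the normalized base change by
$x=s^m$. The local form shows that $X'\to f^{-1}(V)$ is an \'etale Galois cover
with group $\mu_m$, and that $f'$ is a smooth elliptic fibration. So
$R^2f'_*\cO_{X'}=0$, and contraction with the pullback of $\alpha$ is an
equivariant isomorphism $f'_*T_{X'/V'}\to R^1f'_*\cO_{X'}$ by
Lemma~\ref{lem-contr}. Pushing forward to $V$ and taking $\mu_m$-invariants gives
ii) and iii) over $V$.
\end{proof}

\subsection{Proof of Proposition~\ref{pro-I}}

Take $U$, $\fa$ and $Y$ from Lemma~\ref{lem-U}. If $d=2$, let $M=F$. If $d=1$, let
$M$ be the disjoint union of $F$ and of projective resolutions of the components of
$Y$. In both cases $M$ is smooth and projective, and maps to $Y$. Consider the
Hodge substructures
\[
K=f^*H^2(B,\bQ),\qquad
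L=\{x\in H^2(X,\bQ)\ :\ x|_M\text{ has type }(1,1)\}.
\]

\step{Step 1: there is a class $\alpha\in L_\bR$ of type $(1,1)$ with
$\alpha^d\cdot F>0$.}
The image of $H^2(X,\bQ)$ in $H^2(M,\bQ)$ is a polarizable Hodge structure. So it
splits as $Q'\oplus Q''$, where $Q'$ is its space of Hodge classes and $Q''$ has no
nonzero morphism to $\bQ(-1)$. Take a K\"ahler class $\omega$ on $X$, write
$\omega|_M=a'+a''$ accordingly, and lift $a'$ to a real $(1,1)$-class $\alpha$ on
$X$. Then $\alpha\in L_\bR$. If $d=1$, then $a''|_F=0$ and
$\alpha\cdot F=\omega\cdot F>0$. If $d=2$, then $a''|_F$ is a real $(1,1)$-class
orthogonal to $\NS(F)$, and the Hodge index theorem gives
$\alpha^2\cdot F=\omega^2\cdot F-(a''|_F)^2>0$.

\step{Step 2: we have}
\begin{equation}\label{eq-surj}
L^{0,2}\subset K^{0,2}+H^1_c(U,\fa)\ctr\alpha .
\end{equation}
An element of $L^{0,2}$ is the class of $\bar\sigma$ for a holomorphic $2$-form
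$\sigma$ with $\sigma|_M=0$. Such a form vanishes on the smooth locus of $Y$. This
is clear if $d=1$. If $d=2$, it holds because for every fiber $\sum m_iF_i$ we have
$\sum m_i\int_{F_i}\sigma\wedge\bar\sigma=\int_F\sigma\wedge\bar\sigma=0$. By
Lemma~\ref{lem-supp}, $[\bar\sigma]$ comes from a class
$c\in H^2_c(X\setminus Y,\cO)$.

The manifold $U$ is connected and noncompact, so the locally free sheaf
$R^2f_*\cO_X$ has no nonzero compactly supported section on it. The Leray spectral
sequence with compact supports therefore gives an exact sequence
\[
H^2_c(U,\cO)\xrightarrow{f^*}H^2_c(X\setminus Y,\cO)
\xrightarrow{\ r\ }H^1_c(U,R^1f_*\cO_X).
\]
This spectral sequence is compatible with cup products. So the map
$\xi\mapsto r(\xi\ctr\alpha)$ on $H^1_c(U,\fa)$ is, up to sign, induced by the
isomorphism in Lemma~\ref{lem-U}.iii). Hence $c=\xi\ctr\alpha+f^*c'$ for some $\xi$
and $c'$, which proves~\eqref{eq-surj}.

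\step{Step 3: the deformation.}
Since $L$ has finite dimension, \eqref{eq-surj} still holds for a
finite-dimensional subspace of $H^1_c(U,\fa)$. Apply Lemma~\ref{lem-twist} to its
image in $H^1_c(X\setminus Y,f^{-1}\fa)$. We get a deformation $(X_t)$ which is
constant near $Y\supset Z$. The maps $M\to X_t$ and $f:X_t\to B$ are holomorphic,
so $K$ and $L$ are Hodge substructures for every $t$.

Apply Lemma~\ref{lem-Green} to $K\subset K+L$. For a dense set of $t$, it gives a
rational class $\lambda$ with
\[
\lambda^d\cdot F>0,\qquad \lambda=\lambda_1+f^*\beta,\qquad
\lambda_1\in H^{1,1}(X_t),\quad\beta\in H^2(B,\bR).
\]
If $B$ is a curve, then $\lambda$ has type $(1,1)$. If $B$ is a surface, put
$n=\lambda\cdot F$. The projection formula gives
$f_*(\lambda^2)=f_*(\lambda_1^2)+2n\beta$, so
\[
2n\lambda-f^*f_*(\lambda^2)=2n\lambda_1-f^*f_*(\lambda_1^2).
\]
The left side is rational, the right side has type $(1,1)$, and the degree on $F$
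is $2n^2>0$. In both cases the Lefschetz $(1,1)$-theorem gives a line bundle $\cL$
on $X_t$ with $\cL^d\cdot F>0$. By Lemma~\ref{lem-Moi}, $X_t$ is Moishezon. \qed

\section{Quotients of tori and of torus bundles}\label{sec-II}

\begin{proof}[Proof of Proposition~\ref{pro-II}]
Let $E$ be the largest abelian subvariety of $A$. Then $\dim E\le1$. This is clear
for a non-projective $2$-torus. A $3$-torus with $a=0$ is not projective and has no
elliptic quotient, so it holds there as well. Every irreducible Moishezon subset of
$P$ lies in an $A$-orbit, by \S\ref{ssec-conv}. It then lies in an $E$-orbit,
because the Albanese torus of a projective resolution of it is projective. So the
preimage in $P$ of a given Moishezon subset of $P/G$ is contained in a $G$-stable
finite union $Z$ of $E$-orbits.

Fix a $G$-invariant K\"ahler class $\omega$, and put
$W=(\Lie A)\ctr\omega\subset H^{0,1}(P)$. By Lemma~\ref{lem-contr}, restriction to
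an orbit maps $W$ isomorphically onto $H^{0,1}(A)$. So the Leray--Hirsch theorem
applies to $P\to P/A$. Since $\dim P/A\le1$, it gives
$H^{0,2}(P)=H^{0,1}(P)\wedge W$.

Let $H\subset H^{0,1}(P)$ be the space of classes which vanish on the $E$-orbits.
As $\dim E\le1$, there is $w\in W$ with $H^{0,1}(P)=H+\bC w$ and
$W=(W\cap H)+\bC w$. Then $w\wedge W=w\wedge(W\cap H)$, and therefore
\[
H^{0,2}(P)=H\wedge W .
\]
The classes in $H$ vanish on $Z$, so they come from $H^1_c(P\setminus Z,\bC)$.
Hence the $G$-equivariant map
\[
H^1_c(P\setminus Z,\bC)\otimes\Lie A\longrightarrow H^1(P,T_P)
\xrightarrow{\ \ctr\,\omega\ }H^{0,2}(P),\qquad
\theta\otimes v\mapsto\pm\,\theta^{0,1}\wedge(v\ctr\omega),
\]
is surjective. The $G$-invariant part $V$ of its source thus maps onto
$H^{0,2}(P)^G$.

Apply Lemma~\ref{lem-twist} to the constant sheaf $\Lie A$ and to $V$. We get a
$G$-equivariant deformation $(P_t)$ constant near $Z$. It is an algebraic
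approximation by Lemma~\ref{lem-Green}, with $K=0$, $L=H^2(P,\bQ)^G$ and
$\alpha=\omega$. Taking $G$-invariants preserves flatness and commutes with base
change, so $(P_t/G)$ is the required deformation of $P/G$.
\end{proof}

\section{Threefolds over a surface of algebraic dimension 0}\label{sec-III}

\subsection{The base orbifold}

A surface in $\cC$ with $a=0$ has a smooth minimal model $\tilde S$ which is a K3
surface or a torus. The curves of $\tilde S$ form finitely many disjoint A-D-E
configurations~\cite{BHPV}. Let $\tilde S\to S$ be their contraction. Then $S$ is
an orbifold with isolated singularities $\bC^2/\Gamma$, $\Gamma\subset\mathrm{SL}_2$,
and it has a holomorphic symplectic form $\sigma$. It contains no curve, so
\emph{every proper analytic subset of $S$ is finite}. Forms, metrics and bundles on
$S$ are understood in the orbifold sense. A \emph{holomorphic family} of tensors is
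one which is smooth in $(x,t)$ and holomorphic in $t$, where $t$ ranges over a disc
$\Delta$.

Let $\cE$ be a holomorphic vector bundle on $S$, and fix Hermitian metrics on $S$
and $\cE$. Let $\mathcal B$ be the space of $\cE$-valued $(0,2)$-forms of H\"older
class $C^{2,1/2}$ which are orthogonal to the harmonic ones. Let $\mathcal B'$ be
the space of $\cE$-valued $4$-forms of class $C^{0,1/2}$ whose integral against
each element of $H^0(S,\cE^\vee)$ is zero. On $(0,2)$-forms, $\db\db^*$ is the
Laplacian. So by Hodge theory and Serre duality on orbifolds~\cite{Bai},
\[
\mathcal D:\mathcal B\to\mathcal B',\qquad \mathcal Du=\db\db^*u\wedge\sigma,
\]
is an isomorphism. The following consequence is used three times.

\begin{lem}\label{lem-IFT}
Let $\Psi:\Delta\times\mathcal B\to\mathcal B'$ be given by a polynomial in $u$ and
its derivatives of order at most $2$, whose coefficients are holomorphic families.
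Suppose that $\Psi(0,0)=0$ and that $\partial_u\Psi(0,0)$ is a nonzero multiple of
$\mathcal D$. Then $\Psi(t,u_t)=0$ for a holomorphic family $u_t$ with $u_0=0$.
\end{lem}

\begin{proof}
The implicit function theorem gives a holomorphic map $t\mapsto u_t\in\mathcal B$.
For small $t$ the equation is elliptic at $u_t$. By Schauder regularity, $u_t$ is
smooth and locally bounded in $t$ in every $C^k$ norm. Cauchy's formula in $t$ then
gives smoothness in $(x,t)$.
\end{proof}

\subsection{Deforming the base}

Let $\sigma_t$ be a holomorphic family of closed complex $2$-forms on $S$ with
$\sigma_0=\sigma$ and $\sigma_t^2=0$. The $3$-form $\Omega=\sigma_t\wedge dt$ is
closed and decomposable, and $\Omega\wedge\bar\Omega$ vanishes nowhere. By the
Newlander--Nirenberg theorem, it is a holomorphic volume form for a unique complex
structure on $S\times\Delta$. We write $S_t$ for the fibers. The vector
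$\partial/\partial\bar t$ has type $(0,1)$, so holomorphic functions for this
structure are holomorphic in $t$.

\begin{lem}\label{lem-surf}
Let $\Sigma\subset S$ be a finite set containing $\Sing S$. There is a family
$\sigma_t$ as above such that:
\begin{enumerate}[label=\textup{\roman*)}]
\item $\sigma_t=\sigma$ on a neighborhood $N$ of $\Sigma$;
\item the class of $\sigma_t$ on $\tilde S$ is orthogonal to $\NS(\tilde S)$;
\item $(S_t)$ is an algebraic approximation of $S$.
\end{enumerate}
\end{lem}

\begin{proof}
As $\tilde S$ is not projective, some nonzero $\gamma\in H^{1,1}(\tilde S)$ is
orthogonal to $\NS(\tilde S)$. It restricts to zero on a neighborhood of the union
of the curves. So it is represented by a closed form $\eta$ vanishing near them,
which we view as a form on $S$. Put
\[
s(t)=-\frac{t^2\int\eta^2}{2\int\sigma\wedge\bar\sigma},\qquad
\tau_t=\sigma+t\eta+s(t)\bar\sigma ,
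\]
so that $\int\tau_t^2=0$. Lemma~\ref{lem-IFT} applies with $\cE=\cO_S$ and
$\Psi(t,u)=(\tau_t+d\db^*u)^2$. It gives closed forms
$\sigma_t=\tau_t+d\db^*u_t$ of square zero.

To obtain i), work in an orbifold chart with group $\Gamma$ around $p\in\Sigma$.
Near $(p,0)$, choose holomorphic coordinates $(z_t,w_t,t)$ for the new structure,
with $\Gamma$ acting linearly on $(z_t,w_t)$. Then $\sigma_t=g\,dz_t\wedge dw_t$ for
an invariant holomorphic unit $g$. We can arrange $g=1$ by multiplying both
coordinates by a square root of $2\int_0^1r\,g(rz_t,rw_t,t)\,dr$. Let $\chi$ be an
invariant cutoff function with small support, equal to $1$ near $p$. In the chart,
replace $\sigma_t$ by $dz'_t\wedge dw'_t$, where
\[
(z'_t,w'_t)=\chi\cdot(z_0,w_0)+(1-\chi)\cdot(z_t,w_t).
\]
The result is still a holomorphic family of closed forms of square zero starting at
$\sigma$. It differs from the old family by exact forms, and equals $\sigma$ near
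$p$.

Now $\sigma_t$ defines a deformation of $\tilde S$. On $\tilde S$, the closed form
$\sigma_t-\tau_t$ is exact off the curves and has degree zero on each of them.
Their intersection matrix is definite, so
$[\sigma_t]=[\sigma]+t\gamma+s(t)[\bar\sigma]$. This proves ii). It also shows that
the Kodaira--Spencer class $\kappa$ satisfies $\kappa\ctr\sigma=\pm\gamma$. Choose
a K\"ahler class $\omega$ on $\tilde S$ with $\omega\cdot\gamma\ne0$. Then
$(\kappa\ctr\omega)\cdot\sigma=\pm\,\omega\cdot\gamma\neq0$. As
$h^{0,2}(\tilde S)=1$, Lemma~\ref{lem-Green} gives iii).
\end{proof}

\subsection{Deforming bundles of Lie algebras}

Let $\fg$ be a holomorphic bundle of Lie algebras on $S$ with fiber
$\mathfrak{sl}_2$. All connections on $\fg$ are required to preserve the bracket.
They form an affine space under the $\fg$-valued $1$-forms, and the curvature
$R(\nabla)$ is a $\fg$-valued $2$-form. Connections with $\nabla^{0,1}=\db$ exist by
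a partition of unity, and they satisfy $R(\nabla)\wedge\sigma=0$.

\begin{lem}\label{lem-conn}
For every sufficiently large finite set $\Sigma$, and $\sigma_t$ as in
Lemma~\ref{lem-surf}, there is a holomorphic family of connections $\nabla_t$ on
$\fg$ such that
\begin{equation}\label{eq-int}
R(\nabla_t)\wedge\sigma_t=0,
\end{equation}
with $\nabla_0^{0,1}=\db$ on $S$ and $\nabla_t^{0,1}=\db$ on a fixed neighborhood
of $\Sigma$.
\end{lem}

\begin{proof}
We first solve~\eqref{eq-int}, and then adjust the solution near $\Sigma$.

\step{Step 1: the case $H^0(S,\fg)=0$.}
The Killing form identifies $\fg$ with $\fg^\vee$, so $\mathcal B'$ is subject to no
integral condition. Choose $\nabla$ with $\nabla^{0,1}=\db$, and apply
Lemma~\ref{lem-IFT} to $\Psi(t,u)=R(\nabla+\db^*u)\wedge\sigma_t$.

\step{Step 2: the case where $\fg$ has a holomorphic section $v\ne0$.}
We take $\Sigma$ to contain the zeros of $v$, and put $S^\circ=S\setminus\Sigma$.
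The Killing square of $v$ is constant, so the values of $v$ on $S^\circ$ lie in a
single adjoint orbit. The frames $\mathfrak{sl}_2\simeq\fg_x$ sending a fixed
element of this orbit to $v(x)$ form a holomorphic principal bundle over $S^\circ$.
Its group is $\bC$ if $v$ is nilpotent, and $\bC^\times$ otherwise. A
$(1,0)$-connection on it induces a connection $\nabla'$ on $\fg|_{S^\circ}$ with
\[
(\nabla')^{0,1}=\db,\qquad\nabla'v=0,\qquad R(\nabla')=\Theta\,v,
\]
where $\Theta$ is a closed scalar $2$-form.

If the group is $\bC$, the principal bundle is smoothly trivial and $\Theta$ is
exact. If it is $\bC^\times$, then $\Theta$ is a constant multiple of the curvature
of an eigenbundle of $\ad v$ with nonzero eigenvalue. This eigenbundle is an
orbifold line bundle on all of $S$, so a power of it defines a line bundle on
$\tilde S$. In both cases $[\Theta]$ is the restriction of a class in
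$\NS(\tilde S)_\bC$. The form $\sigma_t-\sigma$ is closed with compact support in
$S^\circ$, so Lemma~\ref{lem-surf}.ii) gives $\int\Theta\wedge(\sigma_t-\sigma)=0$.
Hence Lemma~\ref{lem-IFT}, with $\cE=\cO_S$, provides scalar $1$-forms
$b_t=\db^*u_t$ such that $b_0=0$ and
\[
db_t\wedge\sigma_t+\Theta\wedge(\sigma_t-\sigma)=0 .
\]
Choose a connection $\nabla$ on $S$ with $\nabla^{0,1}=\db$ which equals $\nabla'$
outside a compact subset of $N$. The form $\nabla v$ has type $(1,0)$ and is
supported in $N$, so $\nabla v\wedge\sigma_t=0$. Moreover
\[
R(\nabla)\wedge\sigma_t=R(\nabla)\wedge(\sigma_t-\sigma)
=\Theta\wedge(\sigma_t-\sigma)\,v .
\]
The connection $\nabla_t=\nabla+b_tv$ has curvature
$R(\nabla)+db_t\,v-b_t\wedge\nabla v$, so it satisfies~\eqref{eq-int}.

\step{Step 3: a gauge transformation.}
Work in a small orbifold chart around $p\in\Sigma$, where $\sigma_t=\sigma$.
By~\eqref{eq-int}, the operators $\nabla_t^{0,1}$ define a $\Gamma$-equivariant
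holomorphic bundle of Lie algebras on the product of the chart with $\Delta$, equal
to $\fg$ at $t=0$. Near $(p,0)$, extend the identity of $\fg$ to a holomorphic
vector bundle isomorphism $h$ from the constant family to this one. Average $h$
over $\Gamma$. Then replace it by $h(h^{\mathsf T}h)^{-1/2}$, the transpose being
taken for the Killing form.

Since $\mathrm{SO}(\mathfrak{sl}_2)=\operatorname{Aut}(\mathfrak{sl}_2)$, we now have
$h_t=\exp(\ad y_t)$ for a holomorphic family $y_t$ of smooth invariant sections of
$\fg$ near $p$. It satisfies $y_0=0$ and
$h_t^{-1}\circ\nabla_t^{0,1}\circ h_t=\db$. Conjugate $\nabla_t$ by
$\exp(\chi\ad y_t)$, with $\chi$ a cutoff function as before. This
preserves~\eqref{eq-int} and $\nabla_0$, and makes $\nabla_t^{0,1}=\db$ near $p$.
\end{proof}

\subsection{Proof of Proposition~\ref{pro-III}}

First consider a $\bP^1$-fibration. By Proposition~\ref{pro-bim}, we may take it to
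be a map $f:X\to S$ with $X$ smooth and $S$ as above. Let $Z\subset X$ be a
Moishezon subset. Its image is Moishezon, hence finite. Let $\Sigma$ be a finite
set containing $f(Z)$, $\Sing S$ and the critical values of $f$, and put
$S^\circ=S\setminus\Sigma$.

Over $S^\circ$, the coherent sheaf $f_*T_{X/S}$ is a bundle of Lie algebras
$\mathfrak{sl}_2$. We identify $f^{-1}(S^\circ)$ with its conic of nilpotent lines,
by sending a point to the vector fields on its fiber which vanish twice there. On
each orbifold chart, the reflexive hull of the pullback of $f_*T_{X/S}$ is locally
free, because the chart is a smooth surface. The bracket extends by Hartogs'
theorem. The Killing form stays nondegenerate, since its discriminant cannot have
an isolated zero. We thus get a bundle $\fg$ on $S$ with fiber $\mathfrak{sl}_2$.

Enlarge $\Sigma$, and take $\sigma_t$ and $\nabla_t$ from Lemmas~\ref{lem-surf}
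and~\ref{lem-conn}. The $\nabla_t$ define a connection on the pullback of $\fg$ to
$S^\circ\times\Delta$, with curvature $R(\nabla_t)+dt\wedge\partial_t\nabla_t$. The
product of this curvature with $\sigma_t\wedge dt$ is zero, so it has no
$(0,2)$-part. The pullback is therefore a holomorphic bundle of Lie algebras for
the new complex structure of $S^\circ\times\Delta$. Its conic of nilpotent lines is
a complex structure on $f^{-1}(S^\circ)\times\Delta$. This is the product structure
over a punctured neighborhood of $\Sigma$, so it extends to a deformation $(X_t)$
constant near $f^{-1}(\Sigma)\supset Z$. The map $f:X_t\to S_t$ is a holomorphic
$\bP^1$-fibration. By Lemma~\ref{lem-Moi} applied to the anticanonical bundle,
$X_t$ is Moishezon whenever $S_t$ is.

Next let $X=(S'\times C)/G$, and let $S$ be the orbifold model of $S'/G$. The
$G$-invariant, generically finite map $q:S'\dashrightarrow S$ is holomorphic,
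because $S$ contains no curve. A Moishezon subset $Z\subset X$ has finite image in
$S$. Apply Lemma~\ref{lem-surf} to a set $\Sigma$ containing this image, $\Sing S$
and the critical values of $q$. As $q$ is \'etale over $S\setminus\Sigma$, the
family $(S_t)$ pulls back to a $G$-equivariant deformation $(S'_t)$ constant near
$q^{-1}(\Sigma)$. The deformation $(S'_t\times C)/G$ of $X$ is constant near $Z$,
and its fiber is Moishezon whenever $S_t$ is. \qed

\section{Conclusion}

\subsection{Proof of Theorems~\ref{thm-main} and~\ref{thm-Lin}}

Let $X$ be a normal threefold in $\cC$. If $X$ is Moishezon, the constant family
shows that it satisfies $(\star)$. Otherwise, Proposition~\ref{pro-models} gives a
model of type I, II or III. This model satisfies $(\star)$ by
Proposition~\ref{pro-I}, \ref{pro-II} or~\ref{pro-III}, and so does $X$ by
Proposition~\ref{pro-bim}.

The set $\Sing X$ has dimension at most $1$, so it is Moishezon. A deformation
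constant near it is locally trivial, since a flat map to $\Delta$ is a submersion
at the smooth points of its fibers. This proves Theorem~\ref{thm-main}, and with it
Theorem~\ref{thm-Lin}. \qed

\subsection{A question}

The treatment of elliptic fibrations in \S\ref{sec-I} does not use the
classification. It does use the dimension, notably in Lemma~\ref{lem-U} and through
the fact that centers of modifications are Moishezon. In view of~\cite{Lin2}, one
may ask whether this restriction can be removed.

\begin{que}
Does every normal variety $X$ in $\cC$ with $a(X)=\dim X-1$ have a locally trivial
algebraic approximation?
\end{que}

\end{document}
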